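\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\title[Stability of Levi flats]{Stability of Levi flat hypersurfaces and their existence in surfaces of $\CP_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a compact real analytic Levi flat hypersurface without transverse invariant measure in a complex surface. For small $\alpha>0$, its infinitesimal Levi flat deformations of class $C^{1,\alpha}$ form a finite dimensional space. When this space is zero, we prove that $L$ is stable: every nearby complex structure has a Levi flat hypersurface of class $C^{1,\alpha}$ near $L$. We deduce that, for every $d\geq5$ and every $\alpha<1$, all surfaces in a nonempty open set of smooth surfaces of degree $d$ in $\CP_3$ contain a compact Levi flat hypersurface of class $C^{1,\alpha}$ with dense leaves. In particular, there are simply connected projective surfaces of Picard number one which such a hypersurface cuts into two Stein domains.
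\end{abstract}
\maketitle

\section{Introduction}

A real hypersurface $L$ of class $C^1$ in a complex manifold $M$ is Levi flat if it is foliated by complex hypersurfaces. When $L$ is of class $C^2$ this means that its Levi form is zero. When $L$ is real analytic it means, by a theorem of E.~Cartan, that $L=\{\Im w=0\}$ in suitable local holomorphic coordinates.

Compact Levi flat hypersurfaces are expected to be rare. Cerveau's conjecture \cite{Ce} excludes them from $\CP_n$, $n\geq2$. For $n\geq3$ this was established, under decreasing regularity assumptions, by Lins Neto \cite{LN}, Siu \cite{Siu}, and Iordan and Matthey \cite{IM}. Brinkschulte \cite{Bri} excluded smooth ones with positive normal bundle from all complex manifolds of dimension at least $3$.

The classical examples in K\"ahler surfaces depend on a special structure of the surface. They lie in fibrations over curves, flat $\CP_1$-bundles, tori, Kummer surfaces, elliptic surfaces \cite{Ne}, and ramified coverings of these \cite{DD}. Linear examples also exist in almost every K3 surface \cite{Koi,Le}. To our knowledge, no example was known in a surface of general type with Picard number one, such as a very general surface of degree $d\geq5$ in $\CP_3$.

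Deformations of Levi flat hypersurfaces in a fixed manifold were studied by Diederich and Ohsawa \cite{DO} for boundaries of disc bundles, and in general by de Bartolomeis and Iordan \cite{BI}. The latter found the equation of infinitesimal deformations and proved rigidity theorems when the Levi foliation is transversally parallelizable or has compact leaves. For compact complex submanifolds much more is known: infinitesimal deformations form a finite dimensional space, and by Kodaira \cite{Ko} a linear condition ensures that the submanifold survives small deformations of $M$. The Levi equation is elliptic only along the leaves, so these results do not carry over directly. We prove that both have analogues in a suitable H\"older class.

In Section 2, $L$ is a compact co-oriented real analytic Levi flat hypersurface in a complex surface, with a positivity property which holds whenever there is no transverse invariant measure. We show that its infinitesimal deformations of class $C^{1,\alpha}$ form a finite dimensional space. \emph{If this space is zero, then $L$ is isolated, and every complex structure close to the given one has a Levi flat hypersurface $C^{1,\alpha}$-close to $L$} (Theorem \ref{stability}). The proof combines Bishop's discs with a nonlinear version of Schwarz's alternating method. The holonomy contracts on average, as in the work of Deroin and Kleptsyn \cite{DK}, and this yields an inequality of Lasota--Yorke type \cite{LY} which takes the place of ellipticity.

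In Section 3 we show that, under a transversality assumption, a rigid curve of positive self-intersection which disappears in a deformation of the surface leaves a Levi flat circle bundle in its place (Theorem \ref{curve}). As an application, \emph{for every $d\geq5$ and $0<\alpha<1$ there is a nonempty open set of smooth surfaces of degree $d$ in $\CP_3$, each containing a compact Levi flat hypersurface of class $C^{1,\alpha}$ with dense leaves} (Theorem \ref{main}). Finally, we show that the conclusion of Theorem \ref{stability} cannot be improved to real analyticity. Our results do not decide Cerveau's conjecture for $\CP_2$.

\section{Deformation theory in the class $C^{1,\alpha}$}

\subsection{Infinitesimal deformations}

In this section $0<\alpha<1$, $(M,J)$ is a complex surface, not necessarily compact, and $L\subset M$ is a compact co-oriented real analytic Levi flat hypersurface. A \emph{flat chart} is a holomorphic chart $(z,w)$, $w=t+iv$, in which $L=\{v=0\}$ and $v>0$ is the positive side. Transition maps between flat charts have the form $(Z(z,w),h(w))$, where $h$ is real and $h'>0$ on the real axis.

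Let $\nu$ be the real normal bundle of the Levi foliation in $L$. In a flat chart, a section of $\nu$ is written $p(z,t)\partial_t$, and a metric is given by $m(z,t)=|\partial_t|$. A change of chart multiplies $p$ and $m$ by positive factors which are constant on the plaques. So the following definitions make sense.

\begin{definition}
$\cH^\alpha(L)$ is the space of sections of $\nu$ of class $C^{1,\alpha}$ for which $p(z,t)$ is harmonic in $z$.
\end{definition}

For smooth $p$, harmonicity says that the Levi form of $\{v=sp\}$ is $O(s^2)$. It is the equation $\delta\delta^cp=0$ of \cite{BI} written in a flat chart.

\begin{definition}
$L$ is $\alpha$-positive if $\nu$ has a smooth metric such that $m^\alpha$ is superharmonic on every plaque, and is not harmonic on any nonempty open subset of a plaque.
\end{definition}

\begin{remark}
If the Levi foliation has no transverse invariant measure, its normal bundle has a metric of positive curvature along the leaves (Canales \cite{Ca}, based on \cite{DK}). This means that $\Delta_z\log m<0$. Since $\Delta_zm^\alpha=\alpha m^\alpha(\Delta_z\log m+\alpha|\nabla_z\log m|^2)$, $L$ is then $\alpha$-positive for all small $\alpha$.
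\end{remark}

\subsection{Local Levi flat fillings}

Let $\D$ be the unit disc, $P[\,\cdot\,]$ its Poisson integral, and $\Gamma=\partial\D\times[-4,4]$. For a real function $g(\zeta,t)$ on $\Gamma$, put $|g|_0=\sup|g|$ and $|g|_1=\sup|\partial_tg|$. Let $[g]$ be the $\alpha$-H\"older constant of $\partial_tg$ in the variable $t$, and set
\[
\|g\|=|g|_0+\operatorname{Lip}_\zeta(g)+[g].
\]
For every $\eta>0$ there is a constant $A_\eta$ such that
\begin{equation}\label{interp}
|g|_1\leq\eta[g]+A_\eta|g|_0 .
\end{equation}
We extend $g$ continuously to $\partial\D\times\mathbb R$, independently of $t$ for $t\geq4$ and for $t\leq-4$. The construction in the next lemma is classical \cite{Bi,Fo}, but we need the precise estimates.

\begin{lemma}\label{filling}
Suppose that $\|g\|$ is small. For each $s\in\mathbb R$ there is a unique function $f(\cdot,s)$, holomorphic on $\D$ and continuous on $\overline\D$, with $\Re f(0,s)=s$ and $\Im f=g(\zeta,\Re f)$ on $\partial\D$. Moreover:

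i) $f$ is continuous and $f-s=O(\|g\|)$. The discs $w=f(z,s)$ are disjoint over $\D$. They fill the graph $v=G(z,t)$ of a continuous function on $\overline\D\times\mathbb R$ which is $|g|_1$-Lipschitz in $t$.

ii) For $s\neq s'$, the quotient $q=(f(\cdot,s)-f(\cdot,s'))/(s-s')$ satisfies $\|q-1\|_{L^2(\partial\D)}=O(|g|_1)$.

iii) For $|z|\leq9/10$ and $|s|\leq7/2$, $f$ is of class $C^1$ and
\[
f-s=O(|g|_0),\quad \partial_sf-1=O(|g|_1),\quad \Im f=P[g(\cdot,s)]+O(\|g\|^2).
\]
The function $\theta=\arg\partial_sf$ is the Poisson integral of $\arctan\partial_tg(\zeta,\Re f(\zeta,s))$.

iv) The $C^{1,\alpha}$ norm of $G$ on $\{|z|\leq4/5,\ |t|\leq3\}$ is $O(\|g\|)$.
\end{lemma}

\begin{proof}
Let $H$ be the conjugation operator, which has norm $1$ on $L^2(\partial\D)$. The problem is equivalent to the equation $x=s-H(g(\cdot,x))$ for $x=\Re f$. By contraction it has a unique solution in $L^2$. The solution depends in a Lipschitz way on $s$, and on $g$ for the norm $|\cdot|_0$, and $\|f-s\|_{L^2}=O(|g|_0)$. Comparing $g$ with its rotations in $\zeta$, we see that $f-s$ has norm $O(\|g\|)$ in $W^{1,2}(\partial\D)$, hence in $C^{1/2}(\overline\D)$. It follows that $f$ is jointly continuous.

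On $\partial\D$ we have $\Im q=a\Re q$ with $|a|\leq|g|_1$, and $\Re q=1-H(a\Re q)$. This gives ii). The boundary values of $q^2$ lie in the closed convex sector $|\arg|\leq2\arctan|g|_1$, so all its values do. By the open mapping theorem and $\Re q(0)=1$, we get $q\neq0$ and $|\arg q|\leq\arctan|g|_1$ on $\D$. Since $s\mapsto\Re f(z,s)$ is proper and onto, i) follows.

If $s'\to s\in[-7/2,7/2]$, then $a\to\partial_tg(\zeta,x(\zeta,s))$ uniformly. So $q$ converges in $L^2$ to a limit $\partial_sf$, which is continuous in $s$ and satisfies the same relations. Its argument is a bounded harmonic function with the stated boundary values. The estimates in iii) follow from Cauchy's formula and $|g(\zeta,x)-g(\zeta,s)|\leq|g|_1|x-s|$.

By ii) and iii), $\theta$ is $\alpha$-H\"older with constant $O(\|g\|)$. Differentiating $G(z,\Re f)=\Im f$ gives $\partial_tG=\tan\theta$ and $\nabla_zG=\nabla_z\Im f-\tan\theta\,\nabla_z\Re f$. This proves iv).
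\end{proof}

\subsection{A fixed point equation for Levi flat deformations}

Fix a Hermitian metric on $M$, a metric $m$ on $\nu$, and finitely many flat charts of which relatively compact parts cover $L$. For a point of $L$ and a small $r>0$, center one of these charts at the point, and rescale $z$ and $w$ so that $|\partial_z|=r$ and $m=r^2$ there. The new charts are defined for $|z|,|w|\leq100$. If the regions $\{|z|\leq2,|w|\leq5\}$ of two of them meet, the transition map differs on these regions by $O(r)$, in the $C^1$ norm, from a map
\begin{equation}\label{rigid}
(z,w)\longmapsto(e^{i\beta}z+z_0,\ w+t_0),\qquad t_0\in\mathbb R .
\end{equation}

Choose a maximal family $(z_j,w_j)_{1\leq j\leq n}$ of such charts whose boxes $\{|z|\leq1/300,\ |t|\leq1/6\}\subset L$ are disjoint. The \emph{cores} $\{|z_j|\leq1/100,\ |t_j|\leq1/2\}$ cover $L$. By comparison of volumes, the boxes $\{|z_j|\leq1,|t_j|\leq2\}$ overlap with multiplicity bounded independently of $r$. So there is a smooth partition of unity $(\chi_j)$ on $L$ with
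\[
\operatorname{supp}\chi_j\subset\{|z_j|\leq\tfrac34,\ |t_j|\leq2\},\qquad
\chi_j\geq c_0\ \text{ on }\{|z_j|\leq\tfrac23,\ |t_j|\leq1\},
\]
where $c_0>0$ does not depend on $r$. In each chart, we regard the $\chi_k$ and the metric as fixed functions of $(z,t)$. We write $m_j$ for the metric in the chart $j$.

Let $J'$ be a complex structure on a fixed neighborhood of $L$, close to $J$ in the $C^\infty$ topology. A small deformation of the complex structure of a closed ball is induced by an embedding close to the identity \cite{Ha}. So we may replace our charts by $J'$-holomorphic ones, still denoted $(z_j,w_j)$. Their $C^4$ distance $\varepsilon$ to the old charts tends to $0$ as $J'\to J$. For $J'=J$ we keep the old charts.

Let $g=(g_1,\dots,g_n)$ be a family of functions on $\Gamma$. Its seminorms are the maxima of those of the $g_j$. For small $\|g\|$, Lemma \ref{filling} gives in each chart $j$ a hypersurface $S_j=\{v_j=G_j(z_j,t_j)\}$, made of $J'$-holomorphic plaques $w_j=f_j(z_j,s)$. Near $\operatorname{supp}\chi_j$ it is $C^1$-close to $L$, so there it is also a graph $v_i=G_{ij}(z_i,t_i)$ in any overlapping chart $i$. We define
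\[
(\cT g)_i=\sum_j\chi_jG_{ij}\quad\text{on }\Gamma .
\]
We define a linear operator $\cP$ in the same way, using the old charts. If $p_j$ denotes the local section $P[g_j(\cdot,t_j)](z_j)\,\partial_{t_j}$ of $\nu$, then
\[
(\cP g)_i\,\partial_{t_i}=\sum_j\chi_jp_j\quad\text{on }\Gamma .
\]

\begin{proposition}\label{glue}
Let $r$ be small enough.

i) If $\|g\|$ and $\varepsilon$ are small and $\cT g=g$, then the pieces $S_j\cap\{|z_j|<4/5,\ |t_j|<5/2\}$ are open subsets covering a compact hypersurface $L'$, which is Levi flat for $J'$. The $C^{1,\alpha}$ distance from $L'$ to $L$ is $O(\|g\|+\varepsilon)$.

ii) Restriction to the sets $\Gamma$ identifies $\cH^\alpha(L)$ with $\{g:\ \|g\|<\infty,\ \cP g=g\}$.
\end{proposition}

\begin{proof}
i) Here $o(1)$ denotes a quantity which is as small as we wish if first $r$, and then $\|g\|+\varepsilon$, are small. Let $S_j^*$ be the union of the closed plaques of $S_j$ with $|s|\leq3$. Its points with $|z_j|=1$ will be called \emph{wall points}. A \emph{vertical line} of the chart $i$ is one along which only $v_i$ varies. For $|z_i|\leq 1$ put $d_i=|v_i-G_i(z_i,t_i)|$, and set
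\[
R_i=\{|z_i|\leq1,\ |t_i|\leq\tfrac52,\ |v_i|\leq1\},\qquad
\mu=\max_{i,j}\ \max_{S_j^*\cap R_i}d_i .
\]
We will show that $\mu=0$.

\emph{Step 1.} Let $\Omega$ be a domain in a plaque of $S_j^*$ on whose closure $|z_i|\leq1$. Let $\omega$ be its harmonic measure seen from $x\in\Omega$. Then
\begin{equation}\label{submean}
d_i(x)\leq(1+o(1))\,\|d_i\|_{L^2(\omega)} .
\end{equation}
Indeed, choose $s$ so that the holomorphic function $F=w_i-f_i(z_i,s)$ on $\Omega$ has $\Re F(x)=0$. Then $\int\Re(F^2)\,d\omega=-d_i(x)^2$. So both $d_i(x)$ and $\|\Re F\|_{L^2(\omega)}$ are at most $\|\Im F\|_{L^2(\omega)}$. By Lemma \ref{filling} i), $|\Im F|\leq d_i+|g|_1|\Re F|$, and (\ref{submean}) follows.

\emph{Step 2.} Let $y$ be a wall point of $S_j^*$, and let $\chi_k(y)$ be computed in the chart $j$. Let $y'$ be obtained by moving $y$ a distance $d=O(\|g\|+\varepsilon)$ along a vertical line of some chart. Then
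\begin{equation}\label{wall}
d\leq(1+o(1))\sum_k\chi_k(y)\,d_k(y') .
\end{equation}
Indeed, for $\chi_k(y)\neq0$ put $\sigma_k=v_j-G_{jk}(z_j,t_j)$ near $y$. The equation $\cT g=g$ says that $\sum\chi_k(y)\sigma_k(y)=0$. By (\ref{rigid}), the derivative of $\sigma_k$ along the vertical lines of any overlapping chart is $1+o(1)$. Hence $|\sum\chi_k(y)\sigma_k(y')|=(1+o(1))d$ and $|\sigma_k(y')|=(1+o(1))d_k(y')$.

\emph{Step 3.} There is $c_2>0$, independent of $r$, such that in the situation of Step 2, if $y'$ belongs to some $S_i^*$, then
\begin{equation}\label{gain}
d\leq(1-c_2)\mu .
\end{equation}
Let $z_*$ be the midpoint between $z_i(y')$ and a nearest point of $\partial\D$. Choose $l$ whose core contains the point of $L$ with coordinates $(z_*,t_i(y'))$ in the chart $i$. Let $\Omega$ be the part of the plaque of $S_i^*$ through $y'$ on which $|z_i|<1$ and $|z_i-z_*|<3/5$. By (\ref{rigid}), on $\overline\Omega$ we have $|z_l|\leq0.61+o(1)$ and $|t_l|\leq1/2+o(1)$. So $d_l\leq\mu$ on $\overline\Omega$, and $\chi_l\geq c_0$ on and near $\overline\Omega$.

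Let $x\in\partial\Omega$ be a wall point, and let $x'\in S_l^*$ be its vertical projection in the chart $l$. We have $d_l(x')=0$, and $d_k(x')\leq\mu$ whenever $\chi_k(x)\neq0$. So (\ref{wall}) gives $d_l(x)\leq(1+o(1))(1-c_0)\mu$. Either $y'$ is itself such a wall point, or these points have harmonic measure at $y'$ bounded below by an absolute constant. By (\ref{submean}), $d_l(y')\leq(1-c_1)\mu$, with $c_1>0$ depending only on $c_0$. Now (\ref{wall}) gives $d\leq(1+o(1))(1-c_0c_1)\mu$, which proves (\ref{gain}).

\emph{Step 4.} Let $x\in S_j^*\cap R_i$, and let $\Omega$ be the component containing $x$ of $\{|z_i|<1,|z_j|<1\}$ in the plaque through $x$. Take $y\in\partial\Omega$; if $|z_i(x)|=1$ or $|z_j(x)|=1$, simply take $y=x$. Since $|t_i(y)|\leq5/2+o(1)$, the vertical projection $\tilde y$ of $y$ on $S_i$, in the chart $i$, lies in $S_i^*$. One of $y,\tilde y$ is a wall point, so $d_i(y)\leq(1-c_2)\mu$ by Step 3. By (\ref{submean}), $\mu\leq(1+o(1))(1-c_2)\mu$. Hence $\mu=0$.

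Thus the compact set $L'=\bigcup S_j^*$ coincides with $S_i$ in each $R_i$. Since the cores cover $L$, i) follows from Lemma \ref{filling} iv).

ii) The restriction of an element of $\cH^\alpha(L)$ is fixed by $\cP$, and it determines that element. Conversely, let $\cP g=g$. We may assume that $\|g\|$ is small. Take for $S_j$ the graph of $p_j$ in the total space of $\nu$, and for its plaques the graphs over the plaques of $L$. Then (\ref{submean}) holds because $d_i^2$ is subharmonic on plaques, and (\ref{wall}) is the triangle inequality. Steps 3 and 4 apply without change. So the $p_j$ glue to an element of $\cH^\alpha(L)$, whose restriction is $\cP g=g$.
\end{proof}

\subsection{An a priori estimate}

From now on $r$ is fixed, $L$ is $\alpha$-positive, and $m$ is the corresponding metric. We replace $[g]$ by an equivalent seminorm, namely the least constant such that, for all $j$,
\[
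|\partial_tg_j(\zeta,t)-\partial_tg_j(\zeta,t')|\leq[g]\,\ell_j(\zeta;t,t')^\alpha,\qquad
\ell_j(\zeta;t,t')=\Big|\int_t^{t'}m_j(\zeta,\tau)\,d\tau\Big| .
\]

\begin{proposition}\label{estimate}
There are constants $\kappa<1$ and $A_0$ such that, for small $\|g\|$ and $\varepsilon$,
\begin{align}
\|\cT g\|&\leq\kappa\|g\|+A_0(|g|_0+\varepsilon),\label{LY}\\
|\cT g-\cP g|_0&\leq A_0(\|g\|^2+\varepsilon).\label{lin}
\end{align}
On a small ball $\{\|g\|\leq\delta\}$, $\cT$ is continuous for $|\cdot|_0$. For all $g$ we have $\|\cP g\|\leq\kappa\|g\|+A_0|g|_0$.
\end{proposition}

\begin{proof}
Put $b=|g|_0+|g|_1+\varepsilon$ and $f=f_j$. We work near $\operatorname{supp}\chi_j$. Let $(Z,W)$ be the transition map from the chart $j$ to the chart $i$. It is holomorphic, and $W=h(w)+O(\varepsilon)$ together with its derivatives. In the chart $i$, the plaques of $S_j$ are graphs $w=F(z,s)$, where $F(Z(z,f),s)=W(z,f)$. Differentiating this identity gives
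\begin{equation}\label{jac}
\partial_sF=\partial_sf\cdot\frac{Z_zW_w-Z_wW_z}{Z_z+Z_w\,\partial_zf}.
\end{equation}
For $g=0$ and $\varepsilon=0$ the last factor is $h'(s)>0$. By Lemma \ref{filling} iii) and Cauchy's estimates, its argument therefore has $C^1$ norm $O(b)$ as a function of $(z,s)$. We also have $F=h(s)+O(|g|_0+\varepsilon)$, $G_{ij}(z,\Re F)=\Im F$, and $\partial_tG_{ij}=\tan\arg\partial_sF$. Hence
\begin{equation}\label{low}
|G_{ij}|+|\nabla_zG_{ij}|=O(|g|_0+\varepsilon),\qquad \partial_tG_{ij}=O(b).
\end{equation}

Next, $\Im W(z,f)=h'(s)P[g_j(\cdot,s)](z)+O(\|g\|^2+\varepsilon)$. The main term is $O(\|g\|)$-Lipschitz in $(z,s)$. For the point of $S_j$ lying over $(\zeta,t)\in\Gamma$ in the chart $i$, the parameters $(z,s)$ differ by $O(|g|_0+\varepsilon)$ from their values for $g=0$, $\varepsilon=0$. This proves (\ref{lin}). The continuity of $\cT$ follows from the Lipschitz dependence of $f$ on $g$.

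It remains to estimate $[\cT g]$. By $\alpha$-positivity and compactness, there is $\kappa_0<1$ with
\[
P[m_j(\cdot,s)^\alpha](z)\leq\kappa_0\,m_j(z,s)^\alpha\qquad\text{for }|z|\leq\tfrac45,\ |s|\leq3 .
\]
Let $(\zeta,t),(\zeta,t')\in\Gamma$ in the chart $i$, with $\chi_j(\zeta,t)\neq0$ and $|t-t'|\leq\tau_0$. Let $(z,s)$ and $(z',s')$ be the parameters of the points of $S_j$ over them. We denote by $\eta$ any quantity which tends to $0$ with $\|g\|+\varepsilon+\tau_0$. Then $|z-z'|=O(|s-s'|)$, and by (\ref{jac}) and the transformation rule of the metric,
\[
m_j(z,s)\,|s-s'|\leq(1+\eta)\,\ell_i(\zeta;t,t').
\]
On $\partial\D$ we have $|\Re f(\cdot,s)-\Re f(\cdot,s')|^\alpha\leq(1+|q-1|)\,|s-s'|^\alpha$. So Lemma \ref{filling} gives
\begin{align*}
|\theta(z,s)-\theta(z,s')|
&\leq[g]\,P\big[\ell_j(\,\cdot\,;\Re f(\cdot,s),\Re f(\cdot,s'))^\alpha\big](z)\\
&\leq(1+\eta)\,[g]\,|s-s'|^\alpha\,P[m_j(\cdot,s)^\alpha](z)\\
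&\leq(1+\eta)\,\kappa_0\,[g]\,\ell_i(\zeta;t,t')^\alpha .
\end{align*}
Since $\theta$ is $O(|g|_1)$-Lipschitz in $z$, (\ref{jac}) yields
\[
|\partial_tG_{ij}(\zeta,t)-\partial_tG_{ij}(\zeta,t')|
\leq(1+\eta)\kappa_0[g]\,\ell_i(\zeta;t,t')^\alpha+O(b)\,|t-t'| .
\]
Fix $\tau_0$ and bounds for $\|g\|$ and $\varepsilon$ so that $(1+\eta)\kappa_0\leq\kappa_1<1$. Multiply by $\chi_j(\zeta,t)$ and sum over $j$. By (\ref{low}), the terms involving derivatives or differences of the $\chi_j$ contribute $O(b)$ to $[\cT g]$, and so do the pairs with $|t-t'|>\tau_0$. Thus $[\cT g]\leq\kappa_1[g]+O(b)$. Together with (\ref{interp}) and (\ref{low}), this gives (\ref{LY}).

Finally, for $\varepsilon=0$, (\ref{lin}) shows that $\cP g$ is the uniform limit of $\lambda^{-1}\cT(\lambda g)$ as $\lambda\to0$. The last assertion follows, since $\|\cdot\|$ is lower semicontinuous for uniform convergence.
\end{proof}

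\subsection{The stability theorem}

\begin{theorem}\label{stability}
Let $L$ be a compact co-oriented real analytic Levi flat hypersurface in a complex surface $(M,J)$. If $L$ is $\alpha$-positive, then $\dim\cH^\alpha(L)<\infty$. If moreover $\cH^\alpha(L)=0$, then:

i) $L$ is the only Levi flat hypersurface of $(M,J)$ in some $C^{1,\alpha}$ neighborhood of $L$.

ii) Every complex structure $J'$ on a fixed neighborhood of $L$ which is sufficiently $C^\infty$-close to $J$ has a compact Levi flat hypersurface $L'$ of class $C^{1,\alpha}$. As $J'\to J$, $L'$ tends to $L$ in the $C^{1,\alpha}$ topology, and foliated charts of $L'$ tend to those of $L$ in the $C^1$ topology.
\end{theorem}

\begin{proof}
Let $E=C(\Gamma)^n$, with the norm $|\cdot|_0$. By Ascoli's theorem, the closed balls of $\|\cdot\|$ are compact convex subsets of $E$. Put $A=2A_0/(1-\kappa)$. A fixed point of $\cP$ satisfies $\|g\|\leq A|g|_0$. So $\cH^\alpha(L)$ is finite dimensional, by Proposition \ref{glue} ii) and Riesz's theorem.

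Suppose that $\cH^\alpha(L)=0$. By compactness and homogeneity, there is $c>0$ such that
\begin{equation}\label{inj}
\|g\|\leq A|g|_0\ \Longrightarrow\ |g-\cP g|_0\geq c\,|g|_0 .
\end{equation}

i) The leaves of a Levi flat hypersurface close to $L$ have small slope in each chart, so they are graphs over $\overline\D$. By the uniqueness in Lemma \ref{filling}, its boundary data $g$ satisfy $\cT g=g$, with $\varepsilon=0$. Then (\ref{LY}), (\ref{inj}) and (\ref{lin}) give $c|g|_0\leq A_0A^2|g|_0^2$. So $g=0$ if $g$ is small, and the hypersurface is $L$.

ii) Take $\delta>0$ small, and then $\varepsilon\leq\delta$ so small that $A_0(A^2\delta^2+\varepsilon)<c\delta$. Let $K=\{\|g\|\leq A\delta\}$. By Proposition \ref{estimate}, both $\cT$ and $\cP$ map $K\cap\{|g|_0\leq\delta\}$ continuously into $K$.

By Dugundji's theorem there is a continuous retraction $R:E\to K$. Replacing $R(g)$ by $(R(g)-R(-g))/2$, we may assume that $R$ is odd. The set
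\[
U=\{g\in E:\ |Rg|_0<\delta,\ |g|_0<A\delta+1\}
\]
is a bounded symmetric open neighborhood of $0$. The maps
\[
\Phi_\lambda=((1-\lambda)\cP+\lambda\cT)\circ R:\ \overline U\to K,\qquad0\leq\lambda\leq1,
\]
form a compact homotopy. A fixed point $g\in\partial U$ of $\Phi_\lambda$ would lie in $K$, and would satisfy $|g|_0=\delta$ and $|g-\cP g|_0\leq|\cT g-\cP g|_0<c\delta$. This contradicts (\ref{inj}).

So $I-\Phi_1$ and $I-\Phi_0$ have the same Leray--Schauder degree on $U$. Since $\Phi_0$ is odd, this degree is odd by Borsuk's theorem (see \cite{De} for these results). Hence $\cT$ has a fixed point in $K$. As $\delta$ is arbitrarily small, ii) follows from Proposition \ref{glue} i) and Lemma \ref{filling} iii).
\end{proof}

\section{Levi flat hypersurfaces in projective surfaces}

\subsection{Circle bundles in affine bundles}

Let $C$ be a compact connected Riemann surface and $N$ a holomorphic line bundle of positive degree on $C$. We assume that $V=H^0(C,K_C\otimes N^{-1})$ is nonzero. By Serre duality, $H^1(C,N)=V^*$.

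Let $Y\to C$ be a holomorphic affine bundle modelled on $N$, with local coordinates $(z,y)$, and let $c$ be a smooth section. The bundle $Y$ is classified by $[\bar\partial c]\in H^1(C,N)$, and every representative of this class is obtained for some $c$. Given a Hermitian metric $e^{-u}|\cdot|$ on $N$, put
\[
\eta=y-c(z),\qquad \Sigma(c,u)=\{|\eta|=e^u\},\qquad \varphi=e^{-2u}\,\overline{c_{\bar z}} .
\]
Here $\varphi$ is a smooth section of $K_C\otimes N^{-1}$. The following computation is essentially that of Berndtsson and Ransford \cite{BR}.

\begin{lemma}\label{levi}
The Levi form of $\Sigma(c,u)$ is a nowhere vanishing multiple of
\[
\Lambda=u_{z\bar z}-|\varphi|^2e^{2u}+\Re(\varphi_{\bar z}\,\eta).
\]
If $\Lambda\equiv0$, the leaves are solutions of the holomorphic Riccati equation $y'=a(z,y)$, where $a=c_z+2u_z\eta+\varphi\eta^2$.
\end{lemma}

\begin{proof}
Let $\varrho=|\eta|^2-e^{2u}$ and $Z=\partial_z+a\partial_y$. Then $Z\varrho=(2u_z+\varphi\eta)\varrho$, so $Z$ is tangent to $\Sigma(c,u)$. Also $\partial\varrho([Z,\overline Z])=-\bar\eta\,a_{\bar z}$. Using $c_{\bar z}=e^{2u}\bar\varphi$, we find
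\[
a_{\bar z}=e^{2u}\,\overline{\varphi_{\bar z}}+2\eta\,(u_{z\bar z}-|\varphi|^2e^{2u})+\varphi_{\bar z}\,\eta^2 .
\]
This polynomial in $\eta$ equals $2\eta\Lambda$ on $\Sigma(c,u)$.
\end{proof}

Let $\varphi\in V\setminus\{0\}$. Since $\deg N>0$, by Kazdan and Warner \cite{KW} there is a unique metric on $N$ with
\begin{equation}\label{KW}
u_{z\bar z}=|\varphi|^2e^{2u}.
\end{equation}
This is a special case of Hitchin's equations \cite{Hi}. The solution is real analytic by elliptic regularity. It depends smoothly on $\varphi$, because the linearization $\partial_z\partial_{\bar z}-2|\varphi|^2e^{2u}$ is invertible. We obtain a smooth map
\[
\mathbf e:V\setminus\{0\}\to H^1(C,N),\qquad \mathbf e(\varphi)=[e^{2u}\bar\varphi\,d\bar z].
\]
In the affine bundle $Y_\varphi$ of class $\mathbf e(\varphi)$, choose $c$ with $c_{\bar z}=e^{2u}\bar\varphi$. By Lemma \ref{levi}, $L_\varphi=\Sigma(c,u)$ is a compact real analytic Levi flat hypersurface.

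\begin{lemma}\label{onto}
The map $\mathbf e$ has regular points.
\end{lemma}

\begin{proof}
With a suitable normalization of Serre duality, (\ref{KW}) gives $\langle\mathbf e(\varphi),\varphi\rangle=\deg N>0$. Also $\mathbf e(\lambda\varphi)=\lambda^{-1}\mathbf e(\varphi)$. So $\mathbf e$ induces a map from the sphere of $V$ to the sphere of $V^*$. By convex combination, this map is homotopic to the one given by a Hermitian product on $V$, and hence it is onto. Thus the image of $\mathbf e$ is $V^*\setminus\{0\}$, and Sard's theorem applies.
\end{proof}

Add a section at infinity to $Y_\varphi$. The Riccati equation makes the resulting $\CP_1$-bundle flat. Over the universal covering $\widetilde C$ there is a first integral $w$, which is a M\"obius coordinate on each fibre, such that $L_\varphi=\{|w|=1\}$ and the section at infinity is $w=\sigma(z)\in\D$. Let $\rho:\pi_1(C)\to\operatorname{Aut}(\D)$ be the monodromy. The map $\sigma$ is holomorphic and equivariant. It is not constant, since $\varphi\not\equiv0$.

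\begin{lemma}\label{dyn}
i) $L_\varphi$ is $\alpha$-positive for every $0<\alpha<1$, and $\nu$ also has a metric with $\Delta_z\log m<0$.

ii) The image of $\rho$ is a cocompact lattice or a dense subgroup of $\operatorname{Aut}(\D)$.
\end{lemma}

\begin{proof}
i) Write $w=e^{it}$ on $L_\varphi$. The Poisson kernel $m=(1-|\sigma|^2)/|e^{it}-\sigma|^2$ defines a global metric on $\nu$. It is harmonic in $z$, and $\nabla_zm\neq0$ wherever $\sigma'\neq0$. So $m^\alpha$ and $\log m$ are superharmonic, and strictly so except over finitely many points of $C$. To get the second metric, add to $\log m$ a small function on $C$ which is strictly superharmonic near these points.

ii) The Euler number of $L_\varphi\to C$ is $\pm\deg N\neq0$, so $\rho$ preserves no probability measure on the circle \cite{Gh}. Every proper closed nondiscrete subgroup of $\operatorname{Aut}(\D)$ preserves one. So the image of $\rho$ is dense or discrete. In the second case, $\sigma$ induces an open map from the compact surface $C$ to $\D/\rho(\pi_1(C))$, and this quotient is therefore compact.
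\end{proof}

\subsection{Infinitesimal rigidity}

\begin{proposition}\label{rigidity}
If $H^0(C,N)=0$ and $\varphi$ is a regular point of $\mathbf e$, then $\cH^\alpha(L_\varphi)=0$ for every $0<\alpha<1$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $p\,\partial_t\in\cH^\alpha(L_\varphi)$. View it as the vector field $\tilde p\,\partial_w$ along the circles $|w|=1$, where $\tilde p=iwp$. For $w\in\D$ put
\[
Q(z,w)=\int_{|\zeta|=1}\frac{\tilde p(z,\zeta)}{(\zeta-w)^4}\,d\zeta .
\]
Up to a constant, this is the third derivative of the part of $\tilde p$ which is holomorphic in $\D$. That part is M\"obius equivariant modulo quadratic polynomials, so $Q\,dw^2$ is M\"obius equivariant. Hence $(1-|w|^2)^2|Q|$ is a continuous function on the disc bundle $\widetilde C\times_\rho\D$.

This function is subharmonic in $z$, because $Q$ is harmonic in $z$. It tends to $0$ at the boundary, because $\tilde p\in C^{1,\alpha}$ gives $Q=O((1-|w|)^{\alpha-2})$. Suppose that its maximum is positive. By the maximum principle, the set where the maximum is attained lifts to $\widetilde C\times E$, where $E\subset\D$ is nonempty, compact and $\rho$-invariant. This contradicts Lemma \ref{dyn} ii). So $Q=0$. As $p$ is real, it is a trigonometric polynomial of degree at most $1$ in $t$, with harmonic coefficients.

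\emph{Step 2.} By Step 1, the normal field $i\tilde p\,\partial_w$ is an infinitesimal M\"obius transformation of each fibre. So it is the normal variation at $s=0$ of a family $\Sigma(c+s\dot c,u+s\dot u)$, where $\dot c$ is a smooth section of $N$ and $\dot u$ is a smooth function. Let $\dot\varphi$ be the corresponding variation of $\varphi$.

Since $p$ is harmonic, $\Lambda=O(s^2)$ along this family. Separating the Fourier modes in Lemma \ref{levi}, we see that $\dot\varphi$ is holomorphic and that $(\dot\varphi,\dot u)$ solves the linearization of (\ref{KW}). So $\dot u$ is the derivative of the solution of (\ref{KW}) in the direction $\dot\varphi$. Differentiating $e^{2u}\bar\varphi=c_{\bar z}$ now gives $d\mathbf e(\dot\varphi)=[\bar\partial\dot c]=0$. Hence $\dot\varphi=0$, then $\dot u=0$, and then $\bar\partial\dot c=0$. Since $H^0(C,N)=0$, we get $\dot c=0$, and so $p=0$.
\end{proof}

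\subsection{Levi flat hypersurfaces near a curve which does not deform}

Let $(X_b)_{b\in B}$ be a holomorphic family of compact connected complex surfaces over a ball $B$ centered at $0$. Let $C\subset X_0$ be a smooth connected curve with normal bundle $N$. We denote by $\operatorname{ob}:T_0B\to H^1(C,N)$ the first order obstruction to deforming $C$ with the surface. It is the connecting homomorphism of the normal sequence of $C$ in the total space of the family.

\begin{theorem}\label{curve}
Suppose that $\deg N>0$, $H^0(C,N)=0$, $H^1(C,N)\neq0$, and that $\operatorname{ob}$ is onto. Let $0<\alpha<1$. Then there is an open set $B'\subset B$, with $0$ in its closure, such that each $X_b$, $b\in B'$, contains a compact Levi flat hypersurface $L_b$ of class $C^{1,\alpha}$ with the following properties:

i) $L_b$ is diffeomorphic to the unit circle bundle of $N$.

ii) All its leaves are dense, and it has no transverse invariant measure.

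iii) $X_b\setminus L_b$ has two components, each a proper modification of a Stein space. They are Stein if $X_b$ contains no curve of negative self-intersection.
\end{theorem}

\begin{proof}
Choose a regular point $\varphi$ of $\mathbf e$. Restrict the family to a line $b=s\xi$, and take local coordinates $(z,y,s)$ on the total space in which $C=\{y=s=0\}$. Two such systems are related by
\[
y'=\lambda(z)y+\beta(z)s+O(|y|^2+|s|^2),
\]
where $(\lambda)$ is the cocycle of $N$ and $(\beta)$ represents $\operatorname{ob}(\xi)$ up to sign. The charts $(z,y/s,s)$ define an open subset of the blow-up along $C$. It is a smooth family of surfaces. Its fibre over $s\neq0$ is $X_{s\xi}$, and its fibre over $0$ is the affine bundle with transition maps $y'=\lambda y+\beta$. Since $\operatorname{ob}$ is onto, we can choose $\xi$ so that this bundle is $Y_\varphi$.

Let $U\Subset Y_\varphi$ be a neighborhood of the disc bundle bounded by $L_\varphi$, and let $J$ be its complex structure. A smooth trivialization near $\overline U$ gives embeddings $\iota_b:U\to X_b$ for $b=s\xi$ with $s\neq0$ small. As $b\to0$, the induced complex structures $J_b$ tend to $J$ and the maps $\iota_b$ tend to the projection $U\to C$, both in the $C^\infty$ topology. The original family is smoothly trivial near each $s\xi$. So we can define $\iota_b$, with the same convergence, for all $b$ in an open set $B'$ containing these points.

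By Lemma \ref{dyn}, Proposition \ref{rigidity} and Theorem \ref{stability}, we obtain $L_b$ satisfying i) for all $b\in B'$ close to $0$. It is connected and bounds a disc bundle, so its complement has two components. We prove ii) and iii) for $b$ close to $0$, and then shrink $B'$.

ii) The leaves of $L_b$ are transverse to the circle fibres. Their holonomy is an action $\rho_b$ of $\pi_1(C)$ on the circle, and $\rho_b(\gamma)\to\rho(\gamma)$ in the $C^1$ topology for each $\gamma$. There is no invariant measure, since the Euler number is nonzero.

By Lemma \ref{dyn} ii), $\rho$ is minimal, and the circle is covered by finitely many open arcs on each of which some $\rho(\gamma)$ has derivative larger than $2$. Let $\ell$ be a Lebesgue number of this covering. For $b$ close to $0$ the same elements still expand, so $\rho_b$ can map any open arc onto an arc of length at least $\ell$. By minimality and compactness, there is a finite subset of $\pi_1(C)$ whose $\rho$-translates of any open arc of length $\ell/2$ cover the circle. Its $\rho_b$-translates of any arc of length $\ell$ then cover the circle too. So $\rho_b$ is minimal.

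iii) We adapt an argument of Brunella \cite{Bru}. Use the charts of Section 2 and a metric with $\Delta_z\log m<0$. Fix $a>0$ so that all the functions $-\log m_j+a\chi_j$ are strictly subharmonic in $z$. On $V_j=\{|z_j|<4/5,\ |t_j|<5/2,\ |v_j|<v_0\}\setminus L_b$, put
\[
\delta_j=\min_s|w_j-f_j(z_j,s)|,\qquad
\psi_j=-\log\delta_j+K\delta_j^2-\log m_j+a\chi_j .
\]
Choose $K$ large, then $v_0$ small, and then $b$ close to $0$. Locally $\psi_j$ is the maximum, over nearby plaques, of the functions
\[
-\log|w_j-f_j|+K|w_j-f_j|^2-\log m_j+a\chi_j .
\]
Their Levi forms are uniformly positive: the second term contributes $K|dw_j-\partial_zf_j\,dz_j|^2$, and $\partial_zf_j$ is small. So $\psi_j$ is strictly plurisubharmonic.

On overlaps, $\delta_im_i/\delta_jm_j$ tends uniformly to $1$ as $v_0\to0$ and $b\to0$, because $L_b\to L_\varphi$ in the $C^1$ topology. Near the lateral boundary of $V_j$ we have $\chi_j=0$, while $\chi_l\geq c_0$ for some $l$. So $\psi_j<\psi_l$ there. Hence $\max_j\psi_j$ is continuous and strictly plurisubharmonic on both sides of $L_b$, near $L_b$, and tends to $+\infty$ at $L_b$. By the theorems of Grauert and Narasimhan \cite{Gr,Na}, each component of $X_b\setminus L_b$ is a proper modification of a Stein space, and the exceptional curves have negative self-intersection.
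\end{proof}

\subsection{Existence of Levi flat hypersurfaces in surfaces of degree $d\geq5$}

\begin{lemma}\label{space}
For every $d\geq5$ there is a smooth connected curve $C\subset\CP_3$, of degree $e$ and genus $g$, such that:

a) $\cI_C(d)$ is globally generated and $H^1(\cI_C(d))=0$;

b) $H^1(\cO_C(d-4))=0$ and $(d-4)e<2g-2$;

c) $H^1(N_{C/\CP_3})=0$.

For $d=5$ one can take $e=9$ and $g=6$.
\end{lemma}

\begin{proof}
\emph{Case $d\geq7$.} Put $n=d-2$. Let $C$ be defined by the maximal minors of a general $n\times(n+1)$ matrix of linear forms. It is smooth and connected, of degree $e=n(n+1)/2$, with resolution
\[
0\to\cO(-n-1)^n\to\cO(-n)^{n+1}\to\cI_C\to0 .
\]
This gives a). It also shows that $\cI_C(n-2)$ has no cohomology. So $H^1(\cO_C(n-2))=0$ and $(n-2)e+1-g=\binom{n+1}{3}$. Hence $2g-2-(n-2)e=e(n-4)/3>0$, which is b).

Since $H^1(\cI_C(n+1))=H^2(\cI_C(n))=0$, the resolution gives $\operatorname{Ext}^2(\cI_C,\cI_C)=0$. We have $\mathcal Hom(\cI_C,\cI_C)=\cO$, $\mathcal Ext^1(\cI_C,\cI_C)=N_{C/\CP_3}$ and $H^3(\cO)=0$. So c) follows from the local-to-global spectral sequence.

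\emph{Case $d=5,6$.} By Mori's theorem (see \cite[Theorem 1.1]{Kn}), there is a smooth quartic $S$ with $\operatorname{Pic}S=\mathbb ZH\oplus\mathbb ZC_0$, where $H$ is the hyperplane class and $C_0$ is a smooth curve of degree $9$ and genus $6$. A class $R=xH+yC_0$ satisfies $(R\cdot H)^2-4R^2=41y^2$. So there is no nonzero class with $R^2=0$, and $R^2=-2$ forces $|R\cdot H|\geq19$. It follows that every effective divisor of degree less than $19$ is nef. If it is nonzero, it is base point free and has $H^1=0$, by Saint-Donat \cite{SD}.

Put $D=C_0-H$. Then $D\cdot H=5$ and $D^2=-4$, so $D$ is not effective. Let $C$ be a general member of $|(d-4)H+D|$, which is $|C_0|$ or $|C_0+H|$. The class $dH-C=4H-D$ has degree $11$ and square $20$, so it is effective by Riemann--Roch. Now a) follows from the exact sequence
\[
0\to\cO(d-4)\to\cI_C(d)\to\cO_S(4H-D)\to0 .
\]
The bundle $K_C(4-d)=\cO_C(D)$ has degree $5d-24>0$. It has no nonzero section, since $H^0(\cO_S(D))=H^1(\cO_S(4-d))=0$. This is b).

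In particular $H^1(\cO_C(4))=0$. The normal sequence
\[
0\to K_C\to N_{C/\CP_3}\to\cO_C(4)\to0
\]
reduces c) to the fact that the obstruction map $H^0(\cO_S(4))\to H^1(K_C)\cong\mathbb C$ is not zero. This holds by the local Torelli theorem: only multiples of $H$ remain of type $(1,1)$ in all first order deformations of $S$ in $\CP_3$.
\end{proof}

\begin{theorem}\label{main}
Let $d\geq5$ and $0<\alpha<1$. There is a nonempty open set, for the classical topology, of smooth surfaces $X\subset\CP_3$ of degree $d$, each of which contains a compact connected Levi flat hypersurface of class $C^{1,\alpha}$ with all leaves dense and with no transverse invariant measure. A very general $X$ in this set has $\operatorname{Pic}X=\mathbb Z\,\cO_X(1)$, and the hypersurface cuts it into two Stein domains.
\end{theorem}

\begin{proof}
Let $C$ be as in Lemma \ref{space}. By a), a general surface $X_0$ of degree $d$ containing $C$ is smooth. Away from $C$ this is Bertini's theorem. Along $C$ it holds because a general section of the globally generated rank two bundle $N^*_{C/\CP_3}(d)$ has no zero.

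By adjunction, $N=N_{C/X_0}=K_C(4-d)$. By b), $\deg N>0$ and $H^0(N)=0$, while $H^1(N)=H^0(\cO_C(d-4))^*\neq0$. For the family of all surfaces of degree $d$ near $X_0$, the map $\operatorname{ob}$ is the composition
\[
H^0(\cO_{\CP_3}(d))\to H^0(\cO_C(d))\to H^1(N),
\]
where the second arrow comes from $0\to N\to N_{C/\CP_3}\to\cO_C(d)\to0$. The first arrow is onto by a), and the second by c). So Theorem \ref{curve} applies. The last assertion follows from the Noether--Lefschetz theorem and Theorem \ref{curve} iii).
\end{proof}

For $d=5$, the hypersurface is a circle bundle of Euler number $\pm1$ over a surface of genus $6$. This example shows that some loss of regularity in Theorem \ref{stability} is unavoidable.

\begin{proposition}
Let $d=5$, $e=9$ and $g=6$. If $b\in B'$ is close enough to $0$ and $\operatorname{Pic}X_b=\mathbb Z\,\cO(1)$, then $L_b$ is not real analytic.
\end{proposition}

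\begin{proof}
Suppose that $L_b$ is real analytic for a sequence of such $b$ tending to $0$. Since $L_b$ has no transverse invariant measure, its Levi foliation extends to a singular holomorphic foliation of $X_b$, by Canales \cite{Ca}. The cotangent bundle of this foliation is $\cO(k_b)$ for some integer $k_b$.

We transport everything to $U$ by $\iota_b$. Let $\omega_b$ be the pull-back of the Fubini--Study Chern form of $\cO(1)$. Fix Hermitian metrics for the $J_b$ which converge as $b\to0$, and let $\Theta_b$ be the Chern form of the induced metric on the cotangent bundle of the leaves. By Garnett's theorem (see \cite{DD}), $L_b$ carries a positive $\partial\bar\partial$-closed current $T_b$ directed by the leaves. Normalize it by $T_b(\omega_b)=1$. Then $T_b(\Theta_b)=k_b$.

The plaques of $L_b$ converge to those of $L_\varphi$ with all their derivatives along the leaves. The limit $\omega$ of the $\omega_b$ comes from $C$ and is positive on the leaves of $L_\varphi$. So a subsequence of $(T_b)$ converges to a current $T$ of the same kind on $L_\varphi$, with $T(\omega)=1$, and $k_b$ tends to the degree against $T$ of the cotangent bundle of the leaves of $L_\varphi$. This bundle is the pull-back of $K_C$. The direct image of $T$ on $C$ is $\partial\bar\partial$-closed, hence a constant multiple of $[C]$. Therefore $k_b\to(2g-2)/e=10/9$, which is impossible for integers.
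\end{proof}

\end{document}
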